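\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\CI}{\mathbf{C}}\newcommand{\RI}{\mathbf{R}}
\newcommand{\ZI}{\mathbf{Z}}\newcommand{\QI}{\mathbf{Q}}
\newcommand{\G}{\Gamma}
\newcommand{\IIi}{\mathrm{II_1}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\abs}[1]{|#1|}

\title{Property (T), ergodic dimension, and the second $\ell^2$-Betti number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be an ergodic equivalence relation of type $\IIi$ with property (T).
We prove that $\beta_2(\Sigma)>0$ for every simply connected two-dimensional
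$R$-complex $\Sigma$, where $\beta_2$ is the second $\ell^2$-Betti number.
No finiteness or approximation property is assumed. This is the analogue in
dimension two of the theorem of Adams and Spatzier that $R$ is not treeable.

It follows that a countable group with $\beta_2=0$ that contains an infinite
Kazhdan subgroup has ergodic dimension at least three. Unlike the known
bounds of this kind, this one does not need any group to have a non-zero
$\ell^2$-Betti number. It also follows that bounded presentations of Kazhdan
equivalence relations have positive Euler characteristic, and that a measured
lamination by simply connected $3$-manifolds of bounded geometry never has
property (T). The main step is to show that, under property (T), a finitely
supported integral $2$-cocycle that vanishes in reduced $\ell^2$-cohomology
has a finitely supported integral primitive.
\end{abstract}

\maketitle

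\section{Introduction}

A measured equivalence relation $R$ of type $\IIi$ can be studied through the
complexes that one can put, in a measurable way, on its classes. Graphs give
rise to the cost $C(R)$ and to the uniform isoperimetric constant $h(R)$, and
Lyons, Pichot and Vassout \cite{LPV} completed Gaboriau's inequality
\cite{Gab} to
\[
2\beta_1(R)\le 2C(R)-2\le h(R).
\]
Property (T) has a delicate position in this theory. A graphing of cost
exactly $1$ is a treeing, and Adams and Spatzier \cite{AS} proved that a
Kazhdan equivalence relation has no treeing. Yet infinite Kazhdan groups have
cost $1$, by a theorem of Hutchcroft and Pete \cite{HP}. So property (T)
forbids an exact equality which can nevertheless be approached.

Here we deal with the next dimension. Following Gaboriau \cite{Gab}, the
\emph{geometric dimension} of $R$ is the least dimension of an $R$-complex
with contractible fibers, and the \emph{ergodic dimension} of a countable
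group is the least geometric dimension of its free probability-preserving
actions. The latter is an invariant of measure equivalence. It is at most $1$
exactly for treeable groups, and many obstructions to treeability are known.
To go beyond dimension two is harder. To our knowledge, all the lower bounds
greater than $2$ in the literature come from a non-zero $\ell^2$-Betti number.
Namely, the ergodic dimension is at least $n$ when $\beta_n\neq0$ \cite{Gab},
and it is at least $n+1$ when $\beta_n$ vanishes for the group but not for one
of its subgroups (Gaboriau and No\^us \cite{GN}). The same holds with
subrelations in place of subgroups. See \cite{CGMT} for an account and for
upper bounds.

Our main result (Theorem \ref{main}) is that if $R$ is ergodic with property
(T), then
\[
\beta_2(\Sigma)>0
\]
for every $R$-complex $\Sigma$ of dimension at most two whose fibers are
connected and have trivial first integral homology. The complex may have
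infinite volume and need not be locally finite. When it has no $2$-cells, this
is the theorem of Adams and Spatzier. When it has finite volume and bounded
geometry, the conclusion reads
\[
\chi(\Sigma)>0,
\]
where $\chi$ is the average Euler characteristic (Corollary \ref{euler}). For
a presentation of $R$, this says that the cost of the generators is strictly
less than $1$ plus the measure of the relators.

For a finite $2$-complex with Kazhdan fundamental group the last inequality is
elementary, since $b_0=1$ and $b_1=0$ give $\chi=1+b_2$. That argument is lost
for equivalence relations. The term $b_0=1$ is replaced by $\beta_0=0$, there
may be no finite quotient on which to count, and only $\chi\ge0$ survives. All
the applications depend on excluding equality.

The first application (Section \ref{ergdim}) is that for every countable group
$\G$ containing an infinite Kazhdan subgroup,
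\[
\beta_2(\G)=0\quad\Longrightarrow\quad \text{the ergodic dimension of $\G$ is at least }3.
\]
This determines the ergodic dimension of all such groups that act properly on
a contractible $3$-complex. The second (Section \ref{three}) is that a Kazhdan
equivalence relation cannot be realized by a lamination of bounded geometry
whose leaves are simply connected $3$-manifolds. The corresponding statement
for $3$-manifold groups is due to Fujiwara \cite{Fuj}, who used geometrization.
Rudd \cite{Rudd} gave another proof, which uses finite covers and applies to
residually finite Poincar\'e duality groups. We use neither tool.

The proof has three steps. In Section \ref{Hausdorff} we show that the second
measurable cohomology of a Kazhdan equivalence relation, with coefficients in
any field of Hilbert spaces, is Hausdorff for convergence in measure. For
finitely presented Kazhdan groups, Hausdorffness in degree two is known, and
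Bader and Sauer \cite{BS} deduced from its $L^1$ version an expansion property
of integral cochains on finite covers. Their work is the closest precedent for
ours. The difficulty in the measured setting is that cochains satisfy no
integrability condition. In Section \ref{Circle} we turn square-summable
primitives into finitely supported integral ones, by reducing them modulo $1$
and using property (T) a second time. Circle-valued cocycles were used for a
related purpose by Jiang \cite{Jiang}, who showed that $H^2(\G,\ZI\G)$ is
torsion-free for Kazhdan groups. In Section \ref{Complexes} we apply this to
the cocycle that fills the triangles of $\Sigma$. If $\beta_2(\Sigma)$ were
zero, we would obtain a measurable choice of a non-empty finite set in each
class, which is impossible.

\section{Closed range in degree two}\label{Hausdorff}

In this section we fix notation, recall the form of property (T) that we use,
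and prove that limits of $2$-coboundaries are coboundaries.

\subsection{Measurable cochains}
Throughout the paper, $R$ is an ergodic equivalence relation of type $\IIi$ on
a standard non-atomic probability space $(X,\mu)$. All maps are Borel, and we
discard $R$-invariant null sets without comment. Fix a countable group $G$ of
automorphisms of $X$ whose orbits are the classes of $R$ \cite{FM}. Fix also a
symmetric probability measure $p$ on $G$, of full support, with $p(1)\ge1/2$.
Let $m$ be the law of $(x,gx)$ under $\mu\otimes p$. This probability measure
on $R$ has the same null sets as the counting measure, and both its marginals
are $\mu$.

A \emph{representation} of $R$ is a Borel field $(H_x)_{x\in X}$ of separable
real Hilbert spaces, with a Borel family of isometric isomorphisms
$\pi(x,y):H_y\to H_x$, $(x,y)\in R$, such that $\pi(x,y)\pi(y,z)=\pi(x,z)$.
Complex Hilbert spaces are regarded as real ones. Property (T) for equivalence
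relations goes back to Zimmer \cite{Zim}. We use it only through the following
theorem of Anantharaman-Delaroche \cite[Section 4]{AD}: $R$ has property (T)
if and only if, for every representation, every map $c(x,y)\in H_x$ satisfies
\begin{equation}\tag{T}\label{T}
c(x,z)=c(x,y)+\pi(x,y)c(y,z)\ \text{ for all } x,y,z
\quad\Longrightarrow\quad c(x,y)=\xi_x-\pi(x,y)\xi_y
\end{equation}
for some Borel section $\xi$. We then call $R$ \emph{Kazhdan}. Every free
ergodic probability-preserving action of an infinite Kazhdan group gives a
Kazhdan equivalence relation \cite[Section 5]{AD}.

We usually use $\pi$ to identify the spaces $H_x$, for $x$ in a class $C$,
with a single space $H_C$. An \emph{$n$-cochain} assigns, in a Borel way, a
vector of $H_C$ to each $(x_0,\dots,x_n)\in C^{n+1}$. We put
\[
df(x,y)=f(y)-f(x),\qquad
d\omega(x,y,z)=\omega(x,y)+\omega(y,z)-\omega(x,z).
\]
Thus \eqref{T} says that $d\omega=0$ implies $\omega=df$. A sequence of
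$n$-cochains $z_k$ tends to $0$ \emph{in measure} if
$\abs{z_k(x,g_1x,\dots,g_nx)}\to0$ in $\mu$-measure for all
$g_1,\dots,g_n\in G$. Since $G$ preserves $\mu$, the map $d$ is continuous.
For $1$-cochains this convergence is given by the complete metric associated
with
\[
\norm\omega=\int_R\min(1,\abs\omega)\,dm.
\]
Let $\rho(\omega)=\inf_f\norm{\omega-df}$ be the distance to the coboundaries.

\begin{theorem}\label{closed}
Let $R$ be Kazhdan, and let $\omega_k$ be $1$-cochains with values in a
representation of $R$.
\begin{enumerate}
\item If $d\omega_k\to0$ in measure, then $\rho(\omega_k)\to0$.
\item If $d\omega_k\to z$ in measure, then $z=d\omega$ for some $1$-cochain
$\omega$.
\end{enumerate}
\end{theorem}

\subsection{Two lemmas}
A function $\varphi:R\to\RI$ is called \emph{positive definite} if it is a
symmetric positive semi-definite kernel on each class and $\varphi(x,x)=1$.
Equivalently, $\varphi(x,y)=\langle\xi_x,\xi_y\rangle$ for a field of unit
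vectors in some representation. The first lemma is a standard consequence of
property (T).

\begin{lemma}\label{uniform}
Let $R$ be Kazhdan. For every $\varepsilon>0$ there is $\delta>0$ such that
every positive definite $\varphi$ with $\int(1-\varphi)\,dm\le\delta$ satisfies
\[
\int_X\big(1-\varphi(x,gx)\big)\,d\mu(x)\le\varepsilon
\qquad\text{for all } g\in G.
\]
\end{lemma}

\begin{proof}
Otherwise there are counterexamples
$\varphi_n(x,y)=\langle\xi^n_x,\xi^n_y\rangle$ with
$\int(1-\varphi_n)\,dm\le4^{-n}$. The formula
$c(x,y)=\bigoplus_n2^{n/2}(\xi^n_y-\xi^n_x)$ defines a cocycle, since
$\int\abs c^2dm<\infty$. By \eqref{T}, $c=df$. If $\abs{f(x)}$ and
$\abs{f(gx)}$ are at most $L$, then $2^{n+1}(1-\varphi_n(x,gx))\le4L^2$. So
for all $g$,
\[
\int_X\big(1-\varphi_n(x,gx)\big)\,d\mu(x)\le 2^{1-n}L^2+4\mu\{\abs f>L\}.
\]
Taking $L$ and then $n$ large gives a contradiction.
\end{proof}

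Let $H$ be a real Hilbert space. The Gaussian kernel is positive
semi-definite, so there is a Hilbert space $\mathcal F(H)$ spanned by unit
vectors $\kappa_u$, $u\in H$, with
\[
\langle\kappa_u,\kappa_v\rangle=e^{-\abs{u-v}^2}.
\]
Translations act on it by the orthogonal maps $\tau_w\kappa_u=\kappa_{u+w}$.
The second lemma attaches an approximate center to every vector close to some
$\kappa_u$. It will replace the barycenter of a measure with no finite moments.

\begin{lemma}\label{center}
Let $M\in\mathcal F(H)$ with $\abs M\le1$, and put
$\Phi(u)=\langle M,\kappa_u\rangle$. Suppose that $\Phi(u)$ and $\Phi(v)$ are
both at least $\sup\Phi-\eta$ and at least $1-1/200$. Then
$1-e^{-\abs{u-v}^2/4}\le4\eta$.
\end{lemma}

\begin{proof}
Put $w=(u+v)/2$ and $t=e^{-\abs{u-v}^2/4}$. We have
$\abs{M-\kappa_u}^2\le2-2\Phi(u)\le1/100$, and likewise for $v$. Hence
$\abs{\kappa_u-\kappa_w}\le\abs{\kappa_u-\kappa_v}\le2/10$ and
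$\abs{M-\kappa_w}\le3/10$. The vector $N=\kappa_u+\kappa_v-2\kappa_w$
satisfies $\langle\kappa_w,N\rangle=-2(1-t)$ and
\[
\abs N^2=6-8t+2t^4=2(1-t)^2(t^2+2t+3)\le12(1-t)^2.
\]
Therefore
\[
-2\eta\le\Phi(u)+\Phi(v)-2\Phi(w)=\langle M,N\rangle
\le\Big(-2+\frac{3\sqrt{12}}{10}\Big)(1-t)\le-\frac{1-t}2.\qedhere
\]
\end{proof}

\subsection{Small approximate cocycles}
Put $\varepsilon_0=1/800$, and let $\delta_0$ be the constant that Lemma
\ref{uniform} associates with it.

\begin{proposition}\label{small}
Let $R$ be Kazhdan. If $\norm{\omega_k}\le\delta_0$ and $d\omega_k\to0$ in
measure, then $\rho(\omega_k)\to0$.
\end{proposition}

\begin{proof}
It is enough to show that every subsequence has a further subsequence along
which $\rho\to0$. So we may assume that $\varphi_k=e^{-\abs{\omega_k}^2}$
converges weak-$*$ in $L^\infty(R,m)$ to some $\varphi$. As $d\omega_k\to0$,
for all $g,h\in G$ we have
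\begin{equation}\label{gram}
\langle\kappa_{\omega_k(x,gx)},\kappa_{\omega_k(x,hx)}\rangle-\varphi_k(gx,hx)
\longrightarrow0\qquad\text{in }L^1(X,\mu).
\end{equation}
Thus each matrix-valued function $x\mapsto(\varphi(g_ix,g_jx))_{i,j}$ is a
weak-$*$ limit of Gram matrices of unit vectors, and $\varphi$ is positive
definite. Since $1-e^{-t^2}\le\min(1,t)$ for $t\ge0$, we have
$\int(1-\varphi)\,dm\le\delta_0$. By Lemma \ref{uniform}, the numbers
\[
a_n=\sum_{g\in G}p^{*n}(g)\int_X\varphi(x,gx)\,d\mu(x)
\]
are all at least $1-\varepsilon_0$. Write
$\varphi(x,y)=\langle\xi_x,\xi_y\rangle$. Then $a_n=\langle T^n\xi,\xi\rangle$,
where $T$ is the $p$-average of the action of $G$ on square-integrable
sections. Our assumptions on $p$ give $0\le T\le1$. So $(a_n)$ is
non-increasing, and $a_{2n}-a_{2n+1}\to0$.

Now put
\[
M_{k,n}(x)=\sum_{g\in G}p^{*n}(g)\,\kappa_{\omega_k(x,gx)}\in\mathcal F(H_C),
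\qquad
\Delta_{k,n}(x,y)=\abs{M_{k,n}(x)-\tau_{\omega_k(x,y)}M_{k,n}(y)}.
\]
For fixed $n$, \eqref{gram} gives $\int\abs{M_{k,n}}^2d\mu\to a_{2n}$ as
$k\to\infty$. Moreover, for $g,h,s\in G$,
\[
\omega_k(x,sx)+\omega_k(sx,hsx)-\omega_k(x,gx)-\omega_k(gx,hsx)\longrightarrow0
\]
in measure, and $hsg^{-1}$ has law $p^{*(2n+1)}$ when $h,s,g$ are independent
with laws $p^{*n},p,p^{*n}$. Expanding the square, we get
\[
\int_R\Delta_{k,n}^2\,dm\longrightarrow2(a_{2n}-a_{2n+1}).
\]
Let $n=n(k)$ tend to infinity slowly enough, and drop it from the notation.
Then
\[
\int\Delta_k^2\,dm\to0,\qquad
\liminf_k\int\abs{M_k}^2d\mu\ge1-\varepsilon_0.
\]

We next show that $q_k=\abs{M_k}^2$ is nearly constant. It takes values in
$[0,1]$, and $\abs{q_k(x)-q_k(y)}\le2\Delta_k(x,y)$. The function
$1-\abs{q_k(x)-q_k(y)}$ is positive definite, being the average over
$t\in[0,1]$ of the indicator that $x$ and $y$ lie on the same side of the
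partition $\{q_k>t\},\{q_k\le t\}$. By Lemma \ref{uniform},
\[
\sup_{g\in G}\int_X\abs{q_k-q_k\circ g}\,d\mu\longrightarrow0.
\]
By ergodicity, the constant $\int q_k\,d\mu$ lies in the $L^2$-closed convex
hull of the functions $q_k\circ g$. Hence $q_k-\int q_k\,d\mu\to0$ in $L^1$,
and the sets $A_k=\{q_k\ge1-1/400\}$ satisfy $\mu(A_k)\to1$.

Finally, for a given $k$ put $\Phi_x(u)=\langle M_k(x),\kappa_u\rangle$. As
$M_k(x)$ is an average of vectors $\kappa_u$, we have $\sup\Phi_x\ge q_k(x)$.
Using a fiberwise dense sequence of sections, choose a Borel section $f_k$ with
$\Phi_x(f_k(x))\ge\sup\Phi_x-1/k$. For $(x,y)\in R$ and $u\in H_C$,
\[
\abs{\Phi_x(u+\omega_k(x,y))-\Phi_y(u)}\le\Delta_k(x,y).
\]
So at both points $f_k(x)$ and $f_k(y)+\omega_k(x,y)$, the function $\Phi_x$
is at least $\sup\Phi_x-\eta$, where $\eta=1/k+2\Delta_k(x,y)$. If $x\in A_k$
and $\eta\le1/400$, Lemma \ref{center} gives
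\[
1-\exp\big(-\abs{\omega_k(x,y)+df_k(x,y)}^2/4\big)\le4\eta.
\]
Since $\mu(A_k)\to1$ and $\eta\to0$ in $m$-measure, we conclude that
$\norm{\omega_k+df_k}\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{closed}]
(1) Suppose that $\rho(\omega_k)\ge\delta$ along a subsequence, where
$0<\delta\le\delta_0/2$. The function $t\mapsto\rho(t\omega_k)$ vanishes at
$0$. It is continuous, because
$\abs{\rho(t\omega_k)-\rho(s\omega_k)}\le\norm{(t-s)\omega_k}$. So there are
$t_k\in(0,1]$ with $\rho(t_k\omega_k)=\delta$, and sections $f_k$ such that
$\omega_k'=t_k\omega_k-df_k$ satisfies $\norm{\omega_k'}\le\delta_0$. Now
$d\omega_k'=t_k\,d\omega_k\to0$ while $\rho(\omega_k')=\delta$. This
contradicts Proposition \ref{small}.

(2) By (1), $\rho(\omega_k-\omega_l)\to0$ as $k,l\to\infty$. Pass to a
subsequence with $\rho(\omega_{k+1}-\omega_k)<2^{-k}$. After adding
coboundaries to the $\omega_k$, one at a time, we have
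$\norm{\omega_{k+1}-\omega_k}<2^{-k}$. The sequence then converges to some
$\omega$, and $d\omega=z$.
\end{proof}

\section{Integral primitives \emph{via} circle-valued cocycles}\label{Circle}

An \emph{$R$-set} is a standard Borel space $D$ with a countable-to-one Borel
map $a:D\to X$. It carries the measure
\[
\nu(A)=\int_X\abs{A\cap a^{-1}(x)}\,d\mu(x).
\]
For a class $C$ we write $D_C=a^{-1}(C)$. The spaces $\ell^2(D_C)$ form a
representation $\ell^2(D)$ of $R$. We write $\ZI[D]$ for the field of
subgroups $\ZI[D_C]$ of finitely supported integer-valued functions. No
uniform bound on supports or values is imposed on cochains with values in
$\ZI[D]$.

Since $\mu$ is finite and invariant and the classes are infinite, a Borel
subset of $X$ that meets each class in a finite set is null. This gives the
following.

\begin{lemma}\label{noinv}
Let $r:D\to\RI$ be a Borel function whose restriction to almost every $D_C$ is
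square-summable. Then $r$ vanishes on almost every $D_C$.
\end{lemma}

\begin{proof}
For each $j\geq1$, the set $a(\{\abs r>1/j\})$ meets almost every class in a
finite set. So it is null, and so is its saturation.
\end{proof}

\begin{theorem}\label{integral}
Let $R$ be Kazhdan and let $D$ be an $R$-set.
\begin{enumerate}
\item Every $1$-cocycle with values in $\ZI[D]$ is the coboundary of a
$0$-cochain with values in $\ZI[D]$.
\item Let $z$ be a $2$-cochain with values in $\ZI[D]$. Suppose that
$d\omega_k\to z$ in measure, for some $1$-cochains $\omega_k$ with values in
$\ell^2(D)$. Then $z=dn$ for a $1$-cochain $n$ with values in $\ZI[D]$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) By \eqref{T}, the cocycle is $df$ with $f(x)\in\ell^2(D_C)$. For
$b\in D_C$, the distance from $f(x)(b)$ to $\ZI$ does not depend on $x\in C$,
and it is square-summable in $b$. By Lemma \ref{noinv} it is zero. So $f(x)$
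is integer-valued and square-summable, hence finitely supported.

(2) By Theorem \ref{closed}, $z=d\omega$ for a cochain $\omega$ with values in
$\ell^2(D)$. For $x,y\in C$, consider the function
\[
u(x,y)=\exp\big(2\pi i\,\omega(x,y)\big)
\]
from $D_C$ to the unit circle. As $d\omega$ is integer-valued,
$u(x,y)u(y,w)=u(x,w)$. We therefore get a new representation of $R$, in which
$H_x=\ell^2(D_C;\CI)$ and $\pi(x,y)$ is multiplication by $u(x,y)$. The
function $c(x,y)=u(x,y)-1$ is square-summable on $D_C$, and
\[
c(x,w)=c(x,y)+u(x,y)\,c(y,w).
\]
By \eqref{T} there are $\xi_x\in\ell^2(D_C;\CI)$ with
$c(x,y)=\xi_x-u(x,y)\xi_y$, that is,
\begin{equation}\label{phase}
u(x,y)\,(1+\xi_y)=1+\xi_x.
\end{equation}
It follows that $r(b)=\abs{1+\xi_x(b)}-1$ does not depend on $x\in C$. Since
$\abs r\le\abs{\xi_x}$ pointwise, Lemma \ref{noinv} gives $r=0$. So we can
write $1+\xi_x=\exp(2\pi i\,\theta(x))$, where $\theta(x)$ takes values in
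$[-1/2,1/2)$. Pointwise $\abs{\theta(x)}\le\abs{\xi_x}/4$, so
$\theta(x)\in\ell^2(D_C)$. By \eqref{phase}, the function
\[
n(x,y)=\omega(x,y)+\theta(y)-\theta(x)
\]
is integer-valued. Being square-summable, it is finitely supported, and
$dn=d\omega=z$.
\end{proof}

\section{The case of two-dimensional complexes}\label{Complexes}

In this section we recall the definitions of $R$-complexes and of their top
$\ell^2$-Betti number, and prove the main theorem.

\subsection{Complexes}
An \emph{$R$-complex} $\Sigma$ consists of an $R$-set of oriented cells in
each dimension, with Borel incidence data that make the cells over each class
$C$ into a non-empty simplicial complex $\Sigma_C$. The $\Sigma_C$ are the
\emph{fibers}. This is the notion of \cite[Section 2]{Gab}, described by means
of a fundamental domain. In dimension two we also allow cells attached along
arbitrary closed edge paths. We write $V$, $E$ and $F$ for the $R$-sets of
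vertices, edges and $2$-cells, and $\partial$ for the cellular boundary.

We call $\Sigma$ \emph{bounded} if its cells have finite total measure and the
number of incidences of a cell, counted with multiplicity, is uniformly
bounded. By the Lusin--Novikov theorem, every $R$-complex is the union of an
increasing sequence of bounded subcomplexes.

\subsection{The second $\ell^2$-Betti number}
If $\Sigma$ is bounded, then $\partial$ is a bounded operator on the
square-summable chains of $\Sigma_C$. The number $\beta_j(\Sigma)$ is the von
Neumann dimension
\[
\int\langle P\delta_\sigma,\delta_\sigma\rangle\,d\nu(\sigma),
\]
where $\sigma$ runs over the $j$-cells and $P$ is the fiberwise orthogonal
projection onto the harmonic $j$-chains. For a general complex of dimension at
most two there are no $2$-boundaries, and the definition in \cite{Gab} becomes
\[
\beta_2(\Sigma)=\sup\{\beta_2(\Sigma') : \Sigma'\subset\Sigma\text{ bounded}\}.
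\]
So $\beta_2(\Sigma)=0$ means that, for every bounded subcomplex, $\partial$ is
injective on the square-summable $2$-chains of almost every fiber. If the
fibers are contractible, then $\beta_2(\Sigma)=\beta_2(R)$
\cite[Th\'eor\`eme 3.13]{Gab}. If $R$ comes from a free action of $\G$, then
$\beta_2(R)=\beta_2(\G)$ \cite{Gab}.

\begin{lemma}\label{inverse}
Let $\Sigma$ have dimension at most two, with $\beta_2(\Sigma)=0$. Then there
are Borel fields of additive maps $L_k:\ZI[E_C]\to\ell^2(F_C)$ such that, for
almost every class $C$,
\[
L_k\partial w\longrightarrow w\qquad\text{for all }w\in\ZI[F_C].
\]
\end{lemma}

\begin{proof}
Let $\Sigma_k=(V_k,E_k,F_k)$ be bounded subcomplexes increasing to $\Sigma$.
In each fiber, let $\partial_k:\ell^2(F_k)\to\ell^2(E)$ be the boundary
operator, and put
\[
L_{k,t}=(\partial_k^*\partial_k+t)^{-1}\partial_k^*\qquad(t>0).
\]
As $\partial_k$ is injective, the spectral theorem gives
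$L_{k,t}\partial\delta_\sigma\to\delta_\sigma$ as $t\to0$, for almost every
$\sigma\in F_k$. Since $\nu(F_k)<\infty$, we can choose $t_k$ such that
$L_k=L_{k,t_k}$ satisfies
\[
\nu\{\sigma\in F_k:\abs{L_k\partial\delta_\sigma-\delta_\sigma}>1/k\}\le2^{-k}.
\]
By the Borel--Cantelli lemma, $L_k\partial\delta_\sigma\to\delta_\sigma$ for
almost every $\sigma\in F$, hence for every $2$-cell of almost every fiber.
\end{proof}

\subsection{Non-vanishing}

\begin{theorem}\label{main}
Let $R$ be a Kazhdan ergodic equivalence relation of type $\IIi$. Let $\Sigma$
be an $R$-complex of dimension at most two such that almost every fiber is
connected and satisfies $H_1(\Sigma_C;\ZI)=0$. Then
\[
\beta_2(\Sigma)>0.
\]
\end{theorem}

\begin{proof}
Suppose that $\beta_2(\Sigma)=0$. By Lemma \ref{inverse}, $\partial$ is
injective on $\ZI[F_C]$. So for almost every class the sequence
\[
0\longrightarrow\ZI[F_C]\stackrel\partial\longrightarrow\ZI[E_C]
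\stackrel\partial\longrightarrow\ZI[V_C]\longrightarrow\ZI\longrightarrow0
\]
is exact. The operator $\partial$ acts on the values of cochains and commutes
with $d$.

The choices below are made among countably many possibilities, so they can be
made in a Borel way. For $x\in C$ choose a vertex $v(x)\in V_C$, regarded as an
element of $\ZI[V_C]$. For $x,y\in C$ choose an edge path
$\gamma(x,y)\in\ZI[E_C]$ from $v(x)$ to $v(y)$. Then $\partial\gamma=dv$, so
$d\gamma$ takes values in the cycles. By exactness there is a unique
$2$-cochain $z$ with values in $\ZI[F]$ such that
\[
\partial z=d\gamma.
\]
The cochains $\omega_k=L_k\gamma$ take values in $\ell^2(F)$, and
$d\omega_k=L_k\partial z\to z$ almost everywhere. By Theorem
\ref{integral}(2), $z=dn$ for a cochain $n$ with values in $\ZI[F]$.

Now $d(\gamma-\partial n)=\partial z-\partial z=0$. By Theorem
\ref{integral}(1), $\gamma-\partial n=df$ for a $0$-cochain $f$ with values in
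$\ZI[E]$. Applying $\partial$, we get
\[
d(v-\partial f)=0.
\]
Thus the finitely supported function $v(x)-\partial f(x)$ on $V_C$ does not
depend on $x\in C$. By Lemma \ref{noinv} it is zero. But the sum of its values
is $1$.
\end{proof}

\subsection{The Euler characteristic}
For a bounded complex of dimension at most two, put
\[
\chi(\Sigma)=\nu(V)-\nu(E)+\nu(F).
\]

\begin{corollary}\label{euler}
If the complex in Theorem \ref{main} is bounded, then $\chi(\Sigma)>0$.
\end{corollary}

\begin{proof}
By additivity of the von Neumann dimension,
$\chi(\Sigma)=\beta_0(\Sigma)-\beta_1(\Sigma)+\beta_2(\Sigma)$. So it suffices
to show that $\beta_1(\Sigma)=0$. This is well known in the simply connected
case. We give a proof by restriction of harmonic chains, in the manner of
\cite{CG} and \cite[Section 2]{LPV}.

Let $P$ be the projection onto the harmonic $1$-chains, and take $v$ and
$\gamma$ as above. Finite cycles are boundaries, so $P$ kills them. Hence
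$P\gamma$ is a cocycle, and $P\gamma=df$ by \eqref{T}. For a vertex $w\in V_C$
put $\hat f(w)=f(x)+P\alpha$, where $x\in C$ and $\alpha$ is an edge path from
$v(x)$ to $w$. This does not depend on the choices, and
\[
P\delta_e=\hat f(e^+)-\hat f(e^-)
\]
for every edge $e$ from $e^-$ to $e^+$. Let $f_N$ be equal to $\hat f$ where
$\abs{\hat f}\le N$ and to $0$ elsewhere. Let $E_N$ be the set of edges with
$\abs{\hat f}\le N$ at both ends. By invariance of $\mu$,
\[
\int_E\sum_{w}\abs{f_N(w)(e')}^2\,d\nu(e')=\int_V\abs{f_N}^2\,d\nu<\infty,
\]
where the sum is over the vertices of the fiber of $e'$. So for almost every
$e'$ the function $\psi(w)=f_N(w)(e')$ is square-summable. If $h$ is a
harmonic chain supported in $E_N$, then
\[
h(e')=\sum_eh(e)\,(P\delta_e)(e')=\langle\partial h,\psi\rangle=0.
\]
Restriction to $E\setminus E_N$ is therefore injective on harmonic chains, and
$\beta_1(\Sigma)\le\nu(E\setminus E_N)$, which tends to $0$.
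\end{proof}

When $V=X$, the edges form a graphing of $R$ of cost $\nu(E)$, and the
$2$-cells are relators. The corollary says that $\nu(E)<1+\nu(F)$.

\section{Some consequences of the main theorem}

\subsection{Ergodic dimension}\label{ergdim}
Theorem \ref{main}, applied to a complex with contractible fibers, gives the
following.

\begin{corollary}\label{geom}
A Kazhdan ergodic equivalence relation of type $\IIi$ with $\beta_2(R)=0$ has
geometric dimension at least $3$.
\end{corollary}

\begin{corollary}\label{groups}
Let $\G$ be a countable group containing an infinite Kazhdan subgroup. If
$\beta_2(\G)=0$, then $\G$ has ergodic dimension at least $3$. If moreover
$\G$ acts with finite stabilizers on a contractible $3$-dimensional simplicial
complex, then every free probability-preserving action of $\G$ has geometric
dimension exactly $3$.
\end{corollary}

\begin{proof}
Let $\Lambda$ be the Kazhdan subgroup. Suppose that some free action of $\G$
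carries a complex $\Sigma$ of dimension at most two with contractible fibers.
We can regard $\Sigma$ as a complex over the orbit relation of $\Lambda$, and
restrict it to almost any ergodic component of $\Lambda$. Corollary \ref{geom}
then gives $\beta_2(\Lambda)>0$. On the other hand, the vanishing of the
top-dimensional $\ell^2$-Betti number of a complex passes to subrelations
\cite[Theorem 5.1]{GN}. So $\beta_2(\G)=0$ forces $\beta_2(\Lambda)=0$, a
contradiction. For the last assertion, a complex on which $\G$ acts with
finite stabilizers gives a complex with the same fibers over every free action
\cite{Gab}.
\end{proof}

\begin{example}
Let $\Lambda$ be a Kazhdan group with a finite $2$-dimensional classifying
space and $b_2(\Lambda)>0$, for instance a torsion-free uniform lattice of
large covolume in $\mathrm{PGL}_3(\QI_p)$. Let $\G$ be the central extension
of $\Lambda$ by $\ZI$ defined by a class of infinite order. Its abelianization
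is finite, so it is Kazhdan \cite[Theorem 1.7.11]{BHV}. It has a
$3$-dimensional classifying space, and its $\ell^2$-Betti numbers vanish
because its center is infinite \cite{CG}. So its ergodic dimension is $3$. For
the trivial extension $\Lambda\times\ZI$, the same value was obtained in
\cite{GN} from the subgroup $\Lambda$, which is absent here.

Corollary \ref{groups} also applies to $\SL_3(\ZI)$, which acts properly on a
contractible $3$-complex \cite{Sou} and has vanishing $\ell^2$-Betti numbers
\cite{Bor}. Every group measure equivalent to one of these groups has ergodic
dimension $3$ as well.
\end{example}

\begin{remark}
Relative property (T) does not suffice in Corollary \ref{groups}. Let $F_2$ be
a free subgroup of rank two and finite index in $\SL_2(\ZI)$. The pair
$(\ZI^2\rtimes F_2,\ZI^2)$ has relative property (T), and
$\beta_2(\ZI^2\rtimes F_2)=0$. But this group is an amalgam of two amenable
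groups over $\ZI^2$. Free actions of infinite amenable groups have geometric
dimension $1$, so a double mapping cylinder gives a contractible complex of
dimension $2$.
\end{remark}

\subsection{Laminations of dimension three}\label{three}
By a \emph{lamination of bounded geometry} over $R$ we mean a bounded
simplicial $R$-complex whose fibers, the \emph{leaves}, are connected
combinatorial manifolds without boundary.

\begin{theorem}\label{lam}
Let $R$ be an ergodic equivalence relation of type $\IIi$. Suppose that it
carries a lamination of bounded geometry whose leaves are $3$-manifolds with
trivial first integral homology. Then $R$ does not have property (T).
\end{theorem}

\begin{proof}
Suppose that $R$ is Kazhdan. Call the lamination $M$, and let $c_j$ be the
measure of its set of $j$-simplices. Each triangle lies in two tetrahedra, and
each vertex link has Euler characteristic $2$. By invariance of $\mu$,
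\[
2c_2=4c_3,\qquad 2c_1-3c_2+4c_3=2c_0.
\]
It follows that $c_0-c_1+c_2-c_3=0$.

The dual graph of $M$ is a $4$-regular measure-preserving graph on the space
of tetrahedra, with one infinite component for each leaf. If its components
had two ends on a set of positive measure, then $R$ would be hyperfinite, hence
treeable, which Theorem \ref{main} excludes. Conley, Gaboriau, Marks and
Tucker-Drob \cite{CGMT} proved that a locally finite measure-preserving graph
with infinite components, almost none of them two-ended, has a Borel spanning
subforest almost all of whose trees are one-ended. Choose such a forest. As in
\cite{CGMT}, we use it to lower the dimension.

For a tetrahedron $t$, let $\sigma(t)$ be the triangle through which the ray
from $t$ to the end of its tree leaves $t$. The map $\sigma$ is injective. Let
$\Sigma$ be the $2$-skeleton of $M$ with all the triangles $\sigma(t)$ removed.
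Then
\[
\chi(\Sigma)=c_0-c_1+(c_2-c_3)=0.
\]
The tetrahedra whose rays pass through $t$ form a finite subtree. Orient them
so that the triangles dual to the edges of this subtree cancel. The boundary
of their sum is then $\pm\sigma(t)$ plus a $2$-chain of $\Sigma$. So
$\partial\sigma(t)$ bounds in $\Sigma$, and
$H_1(\Sigma_C;\ZI)=H_1(M_C;\ZI)=0$. This contradicts Corollary \ref{euler}.
\end{proof}

The leaves need not be aspherical, nor cover a compact manifold. If they are
copies of the universal cover of a closed $3$-manifold, we recover the theorem
of Fujiwara \cite{Fuj} that its fundamental group is Kazhdan only if it is
finite.

\subsection{Fundamental groups}
For a Borel set $Y\subset X$ of positive measure, Gaboriau's compression
formula \cite{Gab} gives $\beta_2(R_{|Y})=\beta_2(R)/\mu(Y)$. If
$0<\beta_2(R)<\infty$, then $R_{|Y}$ can be isomorphic to $R$ only when
$\mu(Y)=1$. Corollary \ref{geom} therefore yields the following.

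\begin{corollary}
A Kazhdan ergodic equivalence relation of type $\IIi$, of geometric dimension
$2$ and with $\beta_2(R)<\infty$, has trivial fundamental group.
\end{corollary}

\begin{remark}
The method has two limits. The reduction modulo $1$ in Theorem \ref{integral}
requires integer coefficients, and we have not proved Theorem \ref{main} under
the weaker assumption $H_1(\Sigma_C;\QI)=0$. Also, only $1$-cochains
exponentiate to representations, so we obtain no lower bound greater than $3$.
In particular, we do not determine the ergodic dimension of $\SL_n(\ZI)$ for
$n\ge4$.
\end{remark}

\end{document}
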